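\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[The Lower Tail of the Cover Time]{The Lower Tail of the Cover Time on an Arbitrary Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p_n(t)$ be the largest probability, over all connected graphs on $n$ vertices and all starting points, that simple random walk visits every vertex within $t$ steps. Dubroff and Kahn, confirming a conjecture of Benjamini, proved that $p_n(sn)$ is exponentially small in $n$ for every fixed $s$. We determine the rate: $-\log p_n(sn) \sim n e^{-s}$ whenever $s \to \infty$ and $ne^{-s} \gg \log n$. Thus the decay is doubly exponential in $s$, and the complete graph is asymptotically extremal. The upper bound extends to reversible Markov chains. It implies that a stationary reversible chain on $n$ states has mean cover time at least $n \log n - n \log\log\log n - O(n)$.
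\end{abstract}

\maketitle

\section{Introduction and Results}
A random walk on $n$ vertices typically needs at least about $n \log n$ steps to visit them all. This paper asks how likely it can be to finish much sooner, when the graph is chosen to make this as likely as possible. The answer is that, to leading order in the exponent, no graph does better than the coupon collector. We first define the quantities involved (\ref{sub:Setup}) and review earlier work (\ref{sub:Known}). The results are stated next (\ref{sub:New}), followed by an outline of the argument (\ref{sub:Idea}). Section~\ref{sec:Proofs} contains the proofs.

\subsection{Setup}
\label{sub:Setup}
Let $(X_j)_{j \geq 0}$ be an irreducible Markov chain on a set $V$ of $n \geq 2$ states, with transition matrix $P$ and stationary law $\pi$. We write $\bbP_\nu$ and $\bbE_\nu$ when $X_0$ has law $\nu$, and $\bbP_x$ and $\bbE_x$ when $X_0 = x$. The {\em cover time} is
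\begin{equation}
  T = \min \big\{ j :\: \{X_0, \dots, X_j\} = V \big\} \,.
\end{equation}
The main example is simple random walk on a connected simple graph $G$, and the main object of study is
\begin{equation}
  p_n(t) = \max_{G,\, x} \ \bbP_x(T \leq t) \,,
\end{equation}
where $G$ ranges over such graphs on $n$ vertices and $x$ over the vertices of $G$.

\subsection{Known Results}
\label{sub:Known}
On the complete graph the mean cover time is $(n-1)\sum_{j<n} 1/j = n \log n + O(n)$. Aldous~\cite{Aldous} showed that $\bbE_\pi T \geq c\, n \log n$ for every reversible chain. Feige~\cite{Feige} found the sharp constant for simple random walk: on every graph and from every vertex,
\begin{equation}
\label{e:Feige}
  \bbE_x T \geq (1-o(1))\, n \log n \,.
\end{equation}
Aldous and Fill~\cite[Chapter~6]{AldousFill} ask whether the complete graph minimizes $\bbE_\pi T$ among all reversible chains on $n$ states.

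Bounds on the mean say little about the lower tail. Benjamini conjectured that covering in linear time is always exponentially unlikely, that is,
\begin{equation}
\label{e:DK}
  c(s) := \liminf_{n \to \infty} -\tfrac1n \log p_n(sn) > 0 \qquad \text{for every } s < \infty \,.
\end{equation}
Benjamini, Gurel-Gurevich and Morris~\cite{BGM} proved the corresponding statement for graphs of bounded degree, with a rate depending on the degree. Yehudayoff~\cite{Yehudayoff} proved it for trees. The full conjecture was established by Dubroff and Kahn~\cite{DubroffKahn}, whose paper is the closest to this one. Their argument does not identify the size of $c(s)$. The complete graph shows that $c(s) \leq (1+o(1))e^{-s}$ as $s \to \infty$. We know of no earlier lower bound of comparable size, nor of a comparable bound for general graphs when $s$ grows with $n$.

More is known for particular graphs. Lower deviations of the cover time of discrete tori are studied in~\cite{CGPV} and~\cite{LSX}. For general graphs, Ding, Lee and Peres~\cite{DLP} related the cover time to the maximum of the Gaussian free field, and Zhai~\cite{Zhai} proved exponential concentration on the scale of the maximal hitting time. We also pass through a Gaussian field, but these concentration bounds are far from what is needed here. On the complete graph they give only a negative power of $n$.

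\subsection{New Results}
\label{sub:New}
The main result identifies the rate of decay of $p_n$.

\begin{theorem}
\label{thm:Graphs}
Let $s = s_n$ be such that $sn$ is an integer, $s \to \infty$ and $n e^{-s} / \log n \to \infty$. Then, as $n \to \infty$,
\begin{equation}
\label{e:Main}
  -\log p_n(sn) \sim n e^{-s} \,.
\end{equation}
Moreover, the optimal constant in \eqref{e:DK} satisfies $c(s) \sim e^{-s}$ as $s \to \infty$.
\end{theorem}

For example, if $\alpha \in (0,1)$, the best possible chance of covering an $n$-vertex graph in $\alpha n \log n$ steps is $\exp\{-(1+o(1))n^{1-\alpha}\}$. The upper bound on $p_n$ is a special case of a non-asymptotic inequality.

\subsubsection*{Assumptions.} From now on the chain is reversible: $\pi_u P(u,v) = \pi_v P(v,u)$. Nothing is assumed about its geometry, its mixing time or the size of its transition probabilities, and holding is allowed. The initial law enters through
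\begin{equation}
  \|\nu\| = \Big( \sum_{x \in V} \nu_x^2 / \pi_x \Big)^{1/2} \geq 1 \,.
\end{equation}
Note that $\|\pi\| = 1$, and that $\|\nu\| \leq n$ for simple random walk on a simple graph.

\begin{theorem}
\label{thm:Chains}
There is an absolute constant $s_0$ such that for every reversible chain on $n$ states, every initial law $\nu$ and every $s \geq s_0$,
\begin{equation}
\label{e:Chains}
  \bbP_\nu(T \leq sn) \leq \|\nu\| \, s^2 \exp \big\{ -(1 - s^{-1/10})\, n e^{-s} \big\} \,.
\end{equation}
\end{theorem}

The proof uses neither \eqref{e:Feige} nor \eqref{e:DK}, and it implies both. For \eqref{e:DK} this is immediate, since $c$ is non-increasing. For the mean we obtain the following.

\begin{prop}
\label{prop:Mean}
If $n$ is large enough, then every reversible chain on $n$ states satisfies
\begin{equation}
\label{e:MeanStat}
  \bbE_\pi T \geq n (\log n - \log\log\log n - 2) \,,
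\end{equation}
and simple random walk on any connected graph with $n$ vertices satisfies $\bbE_x T \geq n(\log n - \log\log n - 1)$ for every $x$.
\end{prop}

The hypotheses cannot simply be dropped. Without reversibility, the deterministic rotation of a cycle has $T = n-1$. Some dependence on $\nu$ is necessary, since a walk on a path with constant drift, started at the upstream end, covers in linear time with high probability. Also, the complete graph is not extremal for small $s$. At $t = n-1$ it gives probability $e^{-n+o(n)}$, while the cycle gives $2^{2-n}$.

We do not determine $c(s)$ exactly for fixed $s$, nor the behavior of $p_n$ in the range $ne^{-s} = O(\log n)$. The question of Aldous and Fill is answered only up to the error term in \eqref{e:MeanStat}.

\subsection{Idea of Proof}
\label{sub:Idea}
The scheme resembles one in the work of Louidor and Perkins~\cite{LP} on doubly exponential deviations of the branching random walk. They condition on an early generation, which leaves a large number of independent families. Unless the whole population has been steered to a favorable position, for instance by a common shift, the deviation requires the cooperation of all these families. The rate is then found by optimizing over the collective move.

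A random walk has no genealogy to condition on, but a Gaussian field plays a similar role. Kill the walk at rate $\eps$ and consider the associated Gaussian field $\eta$ on $V$, normalized to have conditional variance one at each site. A covering path forces $\eta$ to have constant sign. On suitable subsets of $V$, the field is the sum of a common part and a last generation of independent noises. Positivity is therefore too costly unless the common part is shifted upwards.

The optimization is now explicit. A shift to height $u$ costs at least $\eps n u^2/2$ in the exponent. At that height each site is still missed with probability about $e^{-u^2/2}$. With $\eps = e^{-s}$, the smallest total cost is
\begin{equation}
\label{e:Heuristic}
  \min_{u \geq 0} \ n \big( \eps u^2/2 + e^{-u^2/2} \big) = \eps n (s + 1) \,.
\end{equation}
Of this, $\eps n s$ pays for surviving $sn$ steps, and $n e^{-s}$ remains.

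Positivity alone would give the Gaussian tail at $u$ in place of $e^{-u^2/2}$, which is smaller by a factor of order $u$. To recover this factor we keep track of the edges traversed at sites where the field is low. The minimization in \eqref{e:Heuristic} is made rigorous by an interpolation that trades the penalty at these sites for a shift of the field.

Several ingredients come from elsewhere. The expansion of Gaussian integrals in paths is classical~\cite{BFS}. The link between paths and signs is due to Lupu~\cite{Lupu}, and we use it in the random current form of Lupu and Werner~\cite{LupuWerner}. Conditioning off a sparse set to force a shift is familiar from entropic repulsion~\cite{BDZ}. We prove all the versions we need, taking for granted only standard Gaussian facts.

\section{Proofs}
\label{sec:Proofs}
After introducing the Gaussian model (\ref{sub:Notation}) we establish its properties (\ref{sub:Prelim}). These are combined to prove Theorem~\ref{thm:Chains} (\ref{sub:ProofChains}), from which Theorem~\ref{thm:Graphs} (\ref{sub:ProofGraphs}) and Proposition~\ref{prop:Mean} (\ref{sub:ProofMean}) follow.

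\subsection{Further notation}
\label{sub:Notation}
Given $s$, set
\begin{equation}
  a = \sqrt{2s} \,, \qquad \eps = e^{-s} = e^{-a^2/2} \,, \qquad
  \theta = a - \frac{11 \log a}{a} \,, \qquad L = 3 a^2 \eps n \,.
\end{equation}
The letters $C$ and $c$ denote positive absolute constants, and $a$ is always assumed to exceed a large absolute constant. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $u^+ = \max(u,0)$. Inequalities between symmetric matrices are in the sense of quadratic forms. A multigraph on $V$ is called connected if it connects all of $V$.

Let $B$ be an irreducible symmetric matrix indexed by $V$, with non-negative entries, zero diagonal and largest eigenvalue at most $1-\eps$. By the Perron--Frobenius theorem $\|B\| \leq 1-\eps$. Hence $A = \Id - B$ satisfies $\eps\, \Id \leq A \leq 2\, \Id$.

For $h \geq 0$ we define a law $\bP_h$, with expectation $\bE_h$, of a pair $(\eta, \omega)$. The field $\eta \in \bbR^V$ has density proportional to $\exp\{-\frac12 \eta \cdot A \eta + h \sum_v \eta_v\}$. Given $\eta$, the multigraph $\omega$ has, independently for each pair $\{u,v\}$, a Poisson number of edges joining $u$ and $v$, with mean
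\begin{equation}
  2 J_{uv} \,, \qquad \text{where } J_{uv} = B_{uv} |\eta_u \eta_v| \,.
\end{equation}
We write $D_v$ for the degree of $v$ in $\omega$, and
\begin{equation}
  b = B \eta \,, \qquad \Omega = \{\eta_v > 0 \text{ for all } v\} \,, \qquad I = \{v :\: \eta_v \leq a/2\} \,.
\end{equation}
Given the other coordinates of the field, $\eta_v$ is normal with mean $b_v + h$ and variance one.

Let $H$ be the multigraph induced by $\omega$ on $V \setminus I$. A vertex $v \in V$ is {\em anchored} if $D_v \geq 1$ and all the edges of $\omega$ at $v$ end in a single component of $H - v$. Here $H - v = H$ if $v \in I$. A vertex is {\em good} if it is anchored, lies outside $I$ and has $b_v \in [a/2, 2a]$. All other vertices are {\em bad}. Finally, for $p \in [0,1]$ put
\begin{equation}
\label{e:fp}
  f_p = 1_\Omega \prod_{v \in I \text{ anchored}} \big(1 - p\, q(D_v) \big) \,, \qquad q(D) = 2^{1-D}(1 - 2^{-D}) \,.
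\end{equation}
Observe that $q(0) = 0$ and $0 \leq q(D) \leq \min(\frac12, 2^{1-D})$.

\subsection{Preliminaries}
\label{sub:Prelim}
For a path $\gamma = (\gamma_0, \dots, \gamma_j)$ let $B(\gamma) = \prod_{i<j} B_{\gamma_i \gamma_{i+1}}$. Let $\Gamma_{xy}$ be the sum of $B(\gamma)$ over all paths from $x$ to $y$ that visit every vertex. The first lemma bounds this sum in terms of the field.

\begin{lem}
\label{lem:Paths}
For all $x, y \in V$ we have $\Gamma_{xy} \leq 8\, \bE_0 [\eta_x \eta_y f_1]$.
\end{lem}

\begin{proof}
Let $\xi$ be a standard Gaussian vector in $\bbR^V$ and let $Z = \bbE\, e^{\xi \cdot B\xi/2}$. Then
\begin{equation}
  \bbE \big[\xi_x \xi_y e^{\xi \cdot B \xi/2}\big] = Z\, (\Id - B)^{-1}_{xy} = Z \sum_{\gamma :\, x \to y} B(\gamma) \,.
\end{equation}
This is an identity between power series in the variables $B_{uv}$, one for each pair $\{u,v\}$. All the series in it have non-negative coefficients. Identify the monomial $\prod B_{uv}^{\kappa_{uv}}$ with the multigraph $\kappa$. The product of the monomial of a covering path with any other monomial is a connected multigraph. Comparing coefficients, we get
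\begin{equation}
  Z\, \Gamma_{xy} \leq \sum_{\kappa \text{ connected}} \bbE \Big[ \xi_x \xi_y \prod_{\{u,v\}} \frac{(B_{uv} \xi_u \xi_v)^{\kappa_{uv}}}{\kappa_{uv}!} \Big] \,.
\end{equation}

Let $\partial \kappa$ be the set of vertices of odd degree in $\kappa$. A term above vanishes unless $\partial \kappa = \{x\} \triangle \{y\}$. In that case the integrand is even in each coordinate, so the expectation is $2^n$ times the contribution of the positive orthant. On this orthant, the product equals $e^{\xi \cdot B \xi/2}$ times the probability of $\kappa$ under independent Poisson multiplicities with means $B_{uv}\xi_u\xi_v$. Thus, if $\omega'$ is obtained by keeping each edge of $\omega$ independently with probability $\frac12$, then
\begin{equation}
\label{e:Thinned}
  \Gamma_{xy} \leq 2^n\, \bE_0 \big[ \eta_x \eta_y 1_\Omega 1_E \big] \,, \qquad
  E = \big\{ \omega' \text{ is connected},\ \partial \omega' = \{x\} \triangle \{y\} \big\} \,.
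\end{equation}

Fix $(\eta, \omega)$. We may assume that $\omega$ is connected, since otherwise $E$ cannot occur. Let $U$ be the set of anchored vertices in $I$. No edge joins two vertices of $U$. Moreover $\omega - U$ is connected, because a path through a vertex of $U$ can be rerouted within $H$.

Reveal first the edges of $\omega'$ at $U$. A vertex $v \in U \setminus \{x,y\}$ must get a positive even degree. This has probability $\frac12 - 2^{-D_v} \leq \frac12 (1 - q(D_v))$. A vertex $v \in U \cap \{x,y\}$ gets the required parity with probability $\frac12 \leq 1 - q(D_v)$. These events are independent.

The remaining edges must then produce prescribed parities on $V \setminus U$. For a connected multigraph on $m$ vertices, $\partial$ is a linear map over $\mathbb{F}_2$ from the sets of edges onto the $2^{m-1}$ vertex sets of even size. So this last step succeeds with probability at most $2^{1-n+|U|}$. Altogether, $E$ has conditional probability at most $2^{3-n} \prod_{v \in U} (1 - q(D_v))$. Substituting in \eqref{e:Thinned} gives the lemma.
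\end{proof}

Call a law $\bQ$ of $(\eta, \omega)$ {\em admissible} if
\begin{equation}
  \frac{\dd \bQ}{\dd \bP_h} \leq e^L 1_\Omega \qquad \text{for some } h \in [0, \eps a] \,.
\end{equation}
We write $\bQ[F]$ for the expectation of $F$. When the probability space is enlarged, $\bQ$ is extended by keeping the same density. Note that $h$, $L/n$ and $2\sqrt{L/n}$ are all at most $a^{-9}$. Estimates pass from $\bP_h$ to $\bQ$ as follows.

\begin{lem}
\label{lem:Transfer}
Let $\bQ$ be admissible.
\begin{enumerate}
\item \label{tr:1} We have $\bQ[F] \leq L + \log \bE_h [e^F 1_\Omega]$ whenever the left side is defined.
\item \label{tr:2} Let $S \subseteq V$. Suppose that under $\bP_h$ the vector $(Z_v)_{v \in S}$ is centered Gaussian, has covariance at most $2\,\Id$ and is independent of $Y$. If $F = \sum_{v \in S} F_v(Z_v, Y)$, where each $F_v$ is $1$-Lipschitz in its first argument, then
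\[
  \big| \bQ \big[ F - \bE_h(F \mid Y) \big] \big| \leq n a^{-9} \,.
\]
\item \label{tr:3} Suppose that under $\bP_h$, given $\eta$, the variable $N$ is a sum of independent Poisson or Bernoulli variables with total mean $m(\eta)$. Then $\bQ[N] \leq 2 \bQ[m] + n a^{-9}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~\ref{tr:1} is Jensen's inequality. In part~\ref{tr:2}, given $Y$, the variable $F$ is a $\sqrt{2n}$-Lipschitz function of a standard Gaussian vector. Gaussian concentration gives $\bE_h e^{\lambda (F - \bE_h(F \mid Y))} \leq e^{n \lambda^2}$. Part~\ref{tr:1} with $\lambda = \pm\sqrt{L/n}$ now gives the bound $2\sqrt{nL}$. Part~\ref{tr:3} follows from part~\ref{tr:1} and $\bE_h e^{N - 2m} \leq 1$.
\end{proof}

The next lemma is the conditioning step. It shows that under any admissible law nearly the whole field has been shifted to height at least $\theta$.

\begin{lem}
\label{lem:Shift}
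If $\bQ$ is admissible, then
\begin{equation}
\label{e:Shift}
  \Big| \bQ \Big[ \sum_v (\eta_v - b_v) \Big] \Big| \leq n a^{-3} \qquad \text{and} \qquad
  \bQ \Big[ \sum_v (\theta - b_v)^+ \Big] \leq C n a^{-3} \,.
\end{equation}
\end{lem}

\begin{proof}
Put $\zeta_v = \eta_v - b_v - h$. Under $\bP_h$ the vector $\zeta$ is centered Gaussian with covariance $A$. So the first bound follows from part~\ref{tr:2} of Lemma~\ref{lem:Transfer}.

For the second, let $k = \lceil a^6 \rceil$ and let $w$ be a positive Perron eigenvector of $B$. As in~\cite{Lovasz}, partition $V$ into $k$ possibly empty classes so as to minimize the sum of $B_{uv} w_u w_v$ over pairs in the same class. Moving a single vertex cannot decrease this sum. Hence for every class $S$ and every $v \in S$,
\[
  \sum_{u \in S} B_{vu} w_u \leq (Bw)_v / k \leq w_v / k \,.
\]
By Schur's test, the principal submatrix $B_S$ has norm at most $1/k$.

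Fix a non-empty class $S$ and put $A_S = \Id - B_S$ and $\sigma^2 = k/(k+1)$. Given the field off $S$, the vector $\eta_S$ is Gaussian with some mean $m$ and covariance $A_S^{-1}$, and $\zeta_S = A_S (\eta_S - m)$. Also $0 \leq A_S^{-1} - \sigma^2 \Id \leq (3/k) \Id$. On an enlarged space we may therefore write
\begin{equation}
  \eta_S = \psi + \sigma \xi \,, \qquad \psi = m + \chi \,.
\end{equation}
Here $\xi$ is standard Gaussian, $\chi$ is centered Gaussian with covariance at most $(3/k)\Id$, and $m$, $\chi$, $\xi$ are independent.

Given $\psi$, the coordinates of $\eta_S$ are independent. They are all positive with probability $\exp\{-\sum_{v \in S} g(\psi_v)\}$, where $g(u) = -\log \Phi(u/\sigma)$. Part~\ref{tr:1} of Lemma~\ref{lem:Transfer} therefore gives $\bQ[\sum_{v \in S} g(\psi_v)] \leq L$. The function $g$ is positive, decreasing and convex, so
\[
  g(u) \geq |g'(\theta)| (\theta - u)^+ \geq \varphi(\theta/\sigma) (\theta - u)^+ \geq c\, a^{11} \eps\, (\theta - u)^+ \,.
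\]
It follows that
\begin{equation}
\label{e:Psi}
  \bQ \Big[ \sum_{v \in S} (\theta - \psi_v)^+ \Big] \leq C n a^{-9} \,.
\end{equation}

It remains to replace $\psi$ by $b$. The vector $(b_v + h - \psi_v)_{v \in S}$ equals $\sigma \xi - \zeta_S = \sigma B_S \xi - A_S \chi$. It is centered Gaussian with covariance at most $(13/k)\Id$. By part~\ref{tr:2} of Lemma~\ref{lem:Transfer},
\begin{equation}
\label{e:PsiB}
  \bQ \Big[ \sum_{v \in S} |b_v - \psi_v| \Big] \leq C |S| a^{-3} + n a^{-9} \,.
\end{equation}
Add \eqref{e:Psi} and \eqref{e:PsiB} and sum over the $k$ classes.
\end{proof}

If the average height is not much more than $a$, then almost every vertex is good.

\begin{lem}
\label{lem:Good}
Let $\bQ$ be admissible with $\bQ[\sum_v \eta_v] \leq n (a + 1/a)$. Then the expected number of bad vertices under $\bQ$ is at most $C n a^{-1/4} \log a$.
\end{lem}

\begin{proof}
{\em Step 1: the values $b_v$.} Since $|b_v - a| = (b_v - a) + 2(a - b_v)^+$, the hypothesis and Lemma~\ref{lem:Shift} give
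\begin{equation}
\label{e:Flat}
  \bQ \Big[ \sum_v |b_v - a| \Big] \leq C n a^{-1} \log a \,.
\end{equation}
In particular, the expected number of $v$ with $b_v \notin [a/2, 2a]$ is at most $C n a^{-2} \log a$.

Let $r_v = (\sum_u B_{uv}^2)^{1/2}$. As $A^{-1} \geq \frac12 \Id$, we may write $\eta = Y + \xi/\sqrt2$ with $\xi$ standard Gaussian and independent of $Y$. Given $Y$, the variable $b_v$ is normal with variance $r_v^2/2$, so $\bE_h(|b_v - a| \mid Y) \geq c\, r_v$. Apply part~\ref{tr:2} of Lemma~\ref{lem:Transfer} with $Z = B\xi/\sqrt2$. Together with \eqref{e:Flat} it gives $\sum_v r_v \leq C n a^{-1} \log a$. Hence
\begin{equation}
\label{e:Rows}
  \# \{ v :\: r_v > a^{-3/4} \} \leq C n a^{-1/4} \log a \,.
\end{equation}

\smallskip
{\em Step 2: the neighborhood of $I$.} Let $I^+$ consist of $I$ and its neighbors in $\omega$. With $\zeta$ as in the previous proof, put $F = \sum_v (|\zeta_v| - a/8)^+$. Each $\zeta_v$ is standard normal under $\bP_h$, so Lemma~\ref{lem:Transfer} gives $\bQ[F] \leq n a^{-3}$. If $v \in I$, then $b_v \leq 3a/4$ or $|\zeta_v| \geq a/4$. Therefore
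\[
  |I| \leq \frac8a \Big( F + \sum_v (\theta - b_v)^+ \Big) \,, \qquad \text{and so} \quad \bQ[\,|I|\,] \leq C n a^{-4} \,.
\]
Given $\eta$, the number of edges meeting $I$ is Poisson. On $\Omega$ its mean is at most
\[
  2 \sum_{v \in I} \eta_v b_v \leq a \sum_{v \in I} \big( a/2 + |\zeta_v| \big) \leq a^2 |I| + a F \,.
\]
Part~\ref{tr:3} of Lemma~\ref{lem:Transfer} now gives $\bQ[\,|I^+|\,] \leq C n a^{-2}$.

\smallskip
{\em Step 3: a small dominating set.} Given a positive field $\eta$, let $R$ be a minimizer of
\[
  \Psi(R) = |R| + \sum_{v \notin I} \exp \Big\{ -2 \sum_{u \in R} J_{uv} \Big\}
\]
over sets with $I \subseteq R \subseteq V$, ties being broken by a fixed rule. To bound the minimum, consider a random set $R'$ that contains $I$ and contains each $u \notin I$ independently with probability $\rho_u = \min(1, a^{-3/2} \eta_u)$.

Let $v \notin I$ satisfy $r_v \leq a^{-3/4}$ and $b_v \geq a/2$. Put $y_u = B_{uv} \eta_u$, so that $\sum_u y_u = b_v$ and $2 J_{uv} \geq a y_u$. We claim that, averaging over $R'$,
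\begin{equation}
\label{e:OneU}
  \bbE \exp \{ -2 J_{uv} 1_{u \in R'} \} \leq \exp \big\{ -\tfrac12 a^{-3/4} y_u \big\} \qquad \text{for all } u \,.
\end{equation}
This is clear if $u \in I$ or $\rho_u = 1$. Otherwise the left side is at most $\exp\{-\frac12 \rho_u \min(1, a y_u)\}$. Now $\rho_u \geq a^{-3/4} y_u$ because $B_{uv} \leq a^{-3/4}$. Also $\rho_u a y_u \geq \frac12 a^{1/2} y_u$ because $\eta_u > a/2$. This proves \eqref{e:OneU}.

Multiplying over $u$, the term of $v$ in $\Psi(R')$ has mean at most $\exp\{-a^{1/4}/4\}$. Consequently
\[
  \Psi(R) \leq |I| + a^{-3/2} \sum_u \eta_u + \#\{v :\: r_v > a^{-3/4} \text{ or } b_v < a/2\} + n e^{-a^{1/4}/4} \,.
\]
By Steps 1 and 2, $\bQ[\Psi(R)] \leq C n a^{-1/4} \log a$.

Let $N$ be the set of vertices outside $R$ with no edge of $\omega$ to $R$. Given $\eta$, the events $\{v \in N\}$ are independent, and their probabilities sum to at most $\Psi(R)$. By part~\ref{tr:3} of Lemma~\ref{lem:Transfer} and Step 2, the set
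\[
  \mathcal{D} = (R \cup N \cup I^+) \setminus I
\]
has expected size at most $C n a^{-1/4} \log a$. It dominates $H$, meaning that every vertex of $H$ is in $\mathcal{D}$ or has a neighbor in $\mathcal{D}$.

\smallskip
{\em Step 4: conclusion.} We use a standard observation on dominating sets. Suppose that a dominating set of a connected graph induces a disconnected subgraph. Then two of its pieces are at distance at most three, and they can be merged by adding at most two vertices. Hence $\mathcal{D}$ is contained in a set $\mathcal{D}' \subseteq V \setminus I$ of size at most $3|\mathcal{D}|$ which induces a connected subgraph in each component of $H$.

A vertex $v$ of $H$ outside $\mathcal{D}'$ is not isolated, and its component stays connected when $v$ is removed. If also $v \notin I^+$, then $v$ is anchored. So every bad vertex lies in $\mathcal{D}' \cup I^+$ or has $b_v \notin [a/2, 2a]$.
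\end{proof}

The last lemma produces the factor $e^{-u^2/2}$ of \eqref{e:Heuristic}, with the correct constant.

\begin{lem}
\label{lem:Switch}
For all $p \in [0,1]$ and $h \in [0, \eps a]$,
\begin{equation}
  -\bE_h [\partial_p f_p] \geq (1 - C/a)\, \bE_h \Big[ f_p \sum_{v \text{ good}} e^{-b_v^2/2} \Big] \,.
\end{equation}
\end{lem}

\begin{proof}
Let $F_v$ be the expression \eqref{e:fp} with the condition $\eta_v > 0$ and the factor of $v$, if any, omitted. Then
\[
  -\partial_p f_p = \sum_v F_v\, q(D_v)\, 1\{0 < \eta_v \leq a/2,\ v \text{ anchored}\} \,,
\]
and $f_p = F_v$ when $v$ is good. We compare the two sides of the lemma one vertex at a time.

Fix $v$ and let $\cF_v$ be generated by $(\eta_u)_{u \neq v}$ and $\omega - v$. This determines $b_v$ and the components of $H - v$. We may assume that $\eta_u > 0$ for $u \neq v$ and that $b_v \in [a/2, 2a]$, since otherwise $v$ contributes nothing to the right side. For a component $K$ of $H-v$, let $E_K$ be the event that $D_v \geq 1$ and all edges at $v$ end in $K$. These events partition the event that $v$ is anchored.

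On $E_K$ the vertex $v$ has no edge to $I$ and joins no two components of $H - v$. It therefore affects neither the degrees of the other vertices of $I$ nor whether they are anchored. So on $E_K$ the variable $F_v$ agrees with an $\cF_v$-measurable variable, whatever the value of $\eta_v$. It is thus enough to prove that
\begin{equation}
\label{e:Ratio}
  P_2 \geq (1 - C/a)\, e^{-b_v^2/2} P_1 \,,
\end{equation}
where
\[
  P_1 = \bP_h \big( \eta_v > a/2,\, E_K \mid \cF_v \big) \,, \qquad
  P_2 = \bE_h \big( q(D_v) 1\{0 < \eta_v \leq a/2\} 1_{E_K} \mid \cF_v \big) \,.
\]

Put $b' = \sum_{u \in K} B_{uv} \eta_u$ and $b'' = b_v - b'$. Given $\eta_v = r > 0$, the numbers of edges from $v$ to $K$ and to its complement are independent Poisson variables with means $2rb'$ and $2rb''$. Hence
\[
  P_1 = \int_{a/2}^\infty \varphi(r - b_v - h)\, e^{-2rb''} (1 - e^{-2rb'}) \dd r \leq e^{-ab''} \min(1, 6ab') \,.
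\]
If $D$ is Poisson with mean $2\lambda$, then $\bbE\, q(D) = 2 e^{-\lambda} (1 - e^{-\lambda/2})$. Hence
\[
  P_2 = \int_0^{a/2} \varphi(r - b_v - h)\, e^{-2rb''}\, 2 e^{-rb'} (1 - e^{-rb'/2}) \dd r
  \geq e^{-(b_v + h)^2/2}\, e^{-ab''/2}\, \iota \,,
\]
where $\iota = \int_0^{a/2} 2 \varphi(r) (1 - e^{-rb'/2}) \dd r$. Since $h \leq \eps a$ and $b_v \leq 2a$, the first factor on the right is at least $(1 - 1/a) e^{-b_v^2/2}$.

If $b' \geq a/4$, then $\iota \geq 1 - C/a$ and \eqref{e:Ratio} follows. If $b' < a/4$, then $b'' > a/4$. Since $\iota \geq c \min(1, b')$, in this case
\[
  e^{-ab''/2}\, \iota \geq e^{-ab''}\, c\, e^{a^2/8} \min(1, b') \geq P_1 \,,
\]
and \eqref{e:Ratio} holds again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Chains}}
\label{sub:ProofChains}
We first bound $\bE_0 f_1$ for a general matrix $B$, and then choose $B$ to match the chain.

\subsubsection{The Gaussian estimate.}
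We claim that
\begin{equation}
\label{e:Gaussian}
  \bE_0 f_1 \leq e^{-L_0} \,, \qquad \text{where } L_0 = \eps n \big( 1 + a^2/2 - a^{-1/5} \big) \,.
\end{equation}
We may assume that $\bE_0 f_1 \geq e^{-a^2 \eps n}$, as otherwise there is nothing to prove. Let $\ell(u) = 1 + a(a - u)$. Then $\eps \ell$ is the tangent to $e^{-u^2/2}$ at $u = a$, so by convexity
\begin{equation}
\label{e:Tangent}
  e^{-u^2/2} \geq \eps\, \ell(u) \qquad \text{for } u \geq 1 \,.
\end{equation}
Define
\begin{equation}
  \Xi = \sum_v \ell(\eta_v) \,, \qquad W(p) = \bE_0 \big[ f_p\, e^{-(1-p) \eps \Xi} \big] \,, \qquad p \in [0,1] \,.
\end{equation}
Then $W(1) = \bE_0 f_1$. The variance of $\sum_v \eta_v$ is at most $n/\eps$, and $f_0 \leq 1$. Therefore
\[
  W(0) \leq \exp \big\{ -\eps n (1 + a^2) + \tfrac12 a^2 \eps n \big\} = \exp \big\{ -\eps n (1 + a^2/2) \big\} \,.
\]
So \eqref{e:Gaussian} will follow once we show that
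\begin{equation}
\label{e:Derivative}
  W'(p) / W(p) \leq \eps n a^{-1/5} \qquad \text{for all } p \in [0,1] \,.
\end{equation}

Fix $p$, put $h = (1-p)\eps a$ and let $\bQ$ have density $f_p / \bE_h f_p$ with respect to $\bP_h$. Since $e^{-(1-p)\eps\Xi}$ is proportional to $\dd \bP_h / \dd \bP_0$,
\begin{equation}
\label{e:Wprime}
  \frac{W'(p)}{W(p)} = \eps\, \bQ[\Xi] + \frac{\bE_h [\partial_p f_p]}{\bE_h f_p} \,.
\end{equation}
The law $\bQ$ is admissible. Indeed, by the Cauchy--Schwarz inequality and $f_1^2 \leq f_p$,
\[
  e^{-2a^2 \eps n} \leq (\bE_0 f_1)^2 \leq \bE_h f_p \cdot \bE_h \big[ (\dd \bP_0 / \dd \bP_h)^2 \big]
  \leq \bE_h f_p \cdot e^{h^2 n/\eps} \,,
\]
whence $\bE_h f_p \geq e^{-L}$.

The last term in \eqref{e:Wprime} is non-positive, so \eqref{e:Derivative} is trivial if $\bQ[\Xi] \leq 0$. Otherwise $\bQ[\sum_v \eta_v] \leq n(a + 1/a)$, and Lemma~\ref{lem:Good} applies. We also have
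\begin{equation}
\label{e:Ell}
  \ell(b_v) \leq 1 + 11 \log a + a (\theta - b_v)^+ \,.
\end{equation}
Let $\Sigma = \bQ[\sum_{v \text{ good}} \ell(b_v)]$. By \eqref{e:Ell} and Lemma~\ref{lem:Shift}, $\Sigma \leq C n \log a$. By the same two facts and Lemma~\ref{lem:Good},
\[
  \Sigma = \bQ[\Xi] + a\, \bQ \Big[ \sum_v (\eta_v - b_v) \Big] - \bQ \Big[ \sum_{v \text{ bad}} \ell(b_v) \Big]
  \geq \bQ[\Xi] - C n a^{-1/4} \log^2 a \,.
\]
Lemma~\ref{lem:Switch} and \eqref{e:Tangent} now give
\[
  -\frac{\bE_h [\partial_p f_p]}{\bE_h f_p} \geq (1 - C/a)\, \eps\, \Sigma \geq \eps\, \bQ[\Xi] - C \eps n a^{-1/4} \log^2 a \,.
\]
Substituting in \eqref{e:Wprime} proves \eqref{e:Derivative}, and with it \eqref{e:Gaussian}.

\subsubsection{Return to the chain.}
If $\eps n < 1$, the right side of \eqref{e:Chains} exceeds one. So assume $\eps n \geq 1$. By reversibility the matrix $M_{uv} = \sqrt{\pi_u / \pi_v}\, P(u,v)$ is symmetric, and it has norm one. Put $z = 1 - \eps$ and let $\Delta$ be the diagonal matrix with entries $\Delta_v = 1 - z M_{vv} \in (0,1]$. Define
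\begin{equation}
  B_{uv} = \frac{z M_{uv}}{\sqrt{\Delta_u \Delta_v}} \quad (u \neq v) \,, \qquad B_{vv} = 0 \,.
\end{equation}
Then
\begin{equation}
\label{e:A}
  A = \Id - B = \Delta^{-1/2} (\Id - zM) \Delta^{-1/2} \geq \eps\, \Delta^{-1} \geq \eps\, \Id \,,
\end{equation}
so $B$ is of the kind considered in (\ref{sub:Notation}).

The probability of a trajectory from $x$ to $y$ is $\sqrt{\pi_y/\pi_x}$ times the product of the entries of $M$ along it. Summing over the holding times at each visit, we obtain
\begin{equation}
  \bbE_\nu z^T = \eps \sum_{j \geq 0} z^j\, \bbP_\nu(T \leq j) = \eps \sum_{x,y} \alpha_x \beta_y \Gamma_{xy} \,,
\end{equation}
where $\alpha_x = \nu_x / \sqrt{\pi_x \Delta_x}$ and $\beta_y = \sqrt{\pi_y / \Delta_y}$. By \eqref{e:A}, under $\bP_0$ the centered Gaussian variables
\[
  G_1 = \sqrt{\eps}\, (\alpha \cdot \eta) / \|\nu\| \qquad \text{and} \qquad G_2 = \sqrt{\eps}\, (\beta \cdot \eta)
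\]
have variance at most one. Hence $(\bE_0 |G_1 G_2|^{r})^{1/r} \leq Cr$ for all $r \geq 1$. We apply Lemma~\ref{lem:Paths}, then H\"older's inequality with exponent $r = L_0 \geq 2$, and then \eqref{e:Gaussian}:
\begin{equation}
  \bbE_\nu z^T \leq 8 \|\nu\|\, \bE_0 [G_1 G_2 f_1] \leq C \|\nu\| L_0 (\bE_0 f_1)^{1 - 1/L_0} \leq C \|\nu\| L_0\, e^{-L_0} \,.
\end{equation}
Finally, $z^{-sn} \leq e^{sn(\eps + \eps^2)}$ and $L_0 \leq a^2 \eps n \leq a^3 e^{\eps n / a}$. Since $s = a^2/2$, Markov's inequality gives
\[
  \bbP_\nu(T \leq sn) \leq z^{-sn}\, \bbE_\nu z^T \leq C \|\nu\| a^3 \exp \big\{ -\eps n \big( 1 - a^{-1/5} - a^{-1} - s\eps \big) \big\} \,.
\]
For large $s$ we have $C a^3 \leq s^2$ and $a^{-1/5} + a^{-1} + s \eps \leq s^{-1/10}$. This is \eqref{e:Chains}.
\qed

\subsection{Proof of Theorem~\ref{thm:Graphs}}
\label{sub:ProofGraphs}
Let $t = sn$ be an integer, with $s$ large.

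\medskip
\noindent {\em Lower bound}. Start from a vertex $x$ and draw independent uniform samples from $V$. Deleting immediate repetitions yields simple random walk on the complete graph. So $p_n(t)$ is at least the probability that $t$ samples cover $V$.

Let $u > 0$ solve $u = s(1 - e^{-u})$. Then $s - 1 \leq u \leq s$, so $s - u = s e^{-u} \to 0$ as $s \to \infty$. Take a Poisson number $N$ of samples, with mean $un$. They cover $V$ with probability $(1 - e^{-u})^n$. Conditioned on this event, $N$ has mean $un/(1 - e^{-u}) = t$. By Markov's inequality, $N \leq t$ with conditional probability at least $1/(t+1)$. Therefore
\begin{equation}
\label{e:Lower}
  -\log p_n(t) \leq -n \log(1 - e^{-u}) + \log(t+1) = (1 + \delta(s))\, n e^{-s} + \log(t+1) \,,
\end{equation}
where $\delta(s)$ depends only on $s$ and tends to zero as $s \to \infty$.

\medskip
\noindent {\em Upper bound}. On a connected simple graph $\pi_x \geq n^{-2}$ for all $x$, so $\|\nu\| \leq n$. By Theorem~\ref{thm:Chains},
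\begin{equation}
\label{e:Upper}
  -\log p_n(t) \geq (1 - s^{-1/10})\, n e^{-s} - \log(n s^2) \,.
\end{equation}

Under the hypotheses of the theorem $s \leq \log n$ eventually. The logarithmic terms in \eqref{e:Lower} and \eqref{e:Upper} are then $O(\log n) = o(n e^{-s})$, which gives \eqref{e:Main}. For the statement about $c(s)$, apply both bounds with $t = \lfloor sn \rfloor$, divide by $n$, and let first $n$ and then $s$ tend to infinity.
\qed

\subsection{Proof of Proposition~\ref{prop:Mean}}
\label{sub:ProofMean}
For the first bound, choose $s$ so that $n e^{-s} = 4 \log\log n$. Theorem~\ref{thm:Chains} gives $\bbP_\pi(T \leq sn) \leq (\log n)^{-2 + o(1)}$, uniformly over reversible chains. Hence
\[
  \bbE_\pi T \geq sn\, \bbP_\pi(T > sn) \geq n \big( \log n - \log\log\log n - \log 4 - o(1) \big) \,.
\]
For the second, choose $s$ so that $n e^{-s} = 2 \log n$. Then $\bbP_x(T \leq sn) \leq n^{-1 + o(1)}$, and in the same way $\bbE_x T \geq n(\log n - \log\log n - \log 2 - o(1))$.
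\qed

\begin{thebibliography}{99}

\bibitem{Aldous}
D.~Aldous.
Lower bounds for covering times for reversible Markov chains and random walks on graphs.
{\em J. Theoret. Probab.}, 2:91--100, 1989.

\bibitem{AldousFill}
D.~Aldous and J.~A. Fill.
{\em Reversible Markov Chains and Random Walks on Graphs}.
Unfinished monograph, 2002.

\bibitem{BGM}
I.~Benjamini, O.~Gurel-Gurevich, and B.~Morris.
Linear cover time is exponentially unlikely.
{\em Probab. Theory Related Fields}, 155:451--461, 2013.

\bibitem{BDZ}
E.~Bolthausen, J.-D. Deuschel, and O.~Zeitouni.
Entropic repulsion of the lattice free field.
{\em Comm. Math. Phys.}, 170:417--443, 1995.

\bibitem{BFS}
D.~Brydges, J.~Fr\"ohlich, and T.~Spencer.
The random walk representation of classical spin systems and correlation inequalities.
{\em Comm. Math. Phys.}, 83:123--150, 1982.

\bibitem{CGPV}
F.~Comets, C.~Gallesco, S.~Popov, and M.~Vachkovskaia.
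On large deviations for the cover time of two-dimensional torus.
{\em Electron. J. Probab.}, 18, 2013.

\bibitem{DLP}
J.~Ding, J.~R. Lee, and Y.~Peres.
Cover times, blanket times, and majorizing measures.
{\em Ann. of Math.}, 175:1409--1471, 2012.

\bibitem{DubroffKahn}
Q.~Dubroff and J.~Kahn.
Linear cover time is exponentially unlikely.
{\em Ann. Probab.}, 53, 2025.

\bibitem{Feige}
U.~Feige.
A tight lower bound on the cover time for random walks on graphs.
{\em Random Structures Algorithms}, 6:433--438, 1995.

\bibitem{LSX}
X.~Li, J.~Shi, and Q.~Xu.
Large deviations of cover time of tori in dimensions $d \geq 3$.
arXiv:2411.16398.

\bibitem{LP}
O.~Louidor and W.~Perkins.
Large deviations for the empirical distribution in the branching random walk.
{\em Electron. J. Probab.}, 20, 2015.

\bibitem{Lovasz}
L.~Lov\'asz.
On decomposition of graphs.
{\em Studia Sci. Math. Hungar.}, 1:237--238, 1966.

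\bibitem{Lupu}
T.~Lupu.
From loop clusters and random interlacements to the free field.
{\em Ann. Probab.}, 44:2117--2146, 2016.

\bibitem{LupuWerner}
T.~Lupu and W.~Werner.
A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field.
{\em Electron. Commun. Probab.}, 21, 2016.

\bibitem{Yehudayoff}
A.~Yehudayoff.
Linear cover time for trees is exponentially unlikely.
{\em Chic. J. Theoret. Comput. Sci.}, 2012.

\bibitem{Zhai}
A.~Zhai.
Exponential concentration of cover times.
{\em Electron. J. Probab.}, 23, 2018.

\end{thebibliography}

\end{document}
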